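# Lifespan $\varepsilon^{-9+}$ for small solutions of Whitham-type equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $u_t+uu_x=p(D)u_x$ on the line, for a class of symbols that includes the Whitham equation with any surface tension. For data of size $\varepsilon$ in $H^s$, with no spatial decay assumption, the best known lifespan was of order $\varepsilon^{-2}$. We prove that solutions exist and stay of size $O(\varepsilon)$ for time $\varepsilon^{-8+\delta}$, for every $\delta>0$, at lower regularity than was needed before. Above a fixed Sobolev index we obtain the time $\varepsilon^{-9+\delta}$.

## 1. Introduction

Consider real solutions of
$$u_t+uu_x=p(D)u_x,\qquad u(0)=u_0\in H^s(\mathbb R),\qquad D=-i\partial_x. \tag{1}$$
The main examples are the Whitham equations, with symbols
$$p(\xi)=\Big(\frac{(1+B\xi^2)\tanh\xi}{\xi}\Big)^{1/2},\qquad B\ge0. \tag{2}$$

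### Known results

Ehrnström and Wang [EW] treated even symbols of order $\alpha\in[-1,1]\setminus\{0\}$ that are strictly monotone on $[0,\infty)$ and have an extremum of finite order $2j_*$ at the origin. They proved that data of size $\varepsilon$ in $H^N$, $N\ge\max\{3,2j_*-1\}$, have lifespan $\gtrsim\varepsilon^{-2}$. This extended [HITW, EW2]. To my knowledge it is still the best bound for (1)–(2). The recent bounds $\varepsilon^{-5/4+}$ in [PSTT] and $\varepsilon^{-4/3}$ in [KT] track the shallow-water parameter, but are shorter at fixed depth. Global well-posedness is known for $\alpha$ close enough to $1$ [MPV], in a range that excludes the values $\alpha=\pm\frac12$ of (2).

Longer times are known for other equations. The lifespan $\varepsilon^{-4}$ is proved in [KG] for quasilinear Klein–Gordon equations on the line. Ifrim and Tataru conjectured the lifespan $\varepsilon^{-8}$ for one-dimensional flows with conservative *cubic* nonlinearities, and proved it for Schrödinger equations [IT2, IT3]. They also conjectured that it is generically sharp in the focusing class of [IT2]. See [IPT] for the present state of this program.

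### The result

Put $\omega(\xi)=\xi p(\xi)$. Let $\alpha\in(-1,1]\setminus\{0\}$ and $\beta=\max\{0,-\alpha\}\in[0,1)$. We assume:

* **(H1)** $p$ is real, even and smooth, and $|p^{(k)}(\xi)|\le C_k\langle\xi\rangle^{\alpha-k}$ for all $k\geq 0$.
* **(H2)** $|\omega''(\xi)|\gtrsim\xi^{\alpha-1}$ for large $\xi$.
* **(H3)** If $\alpha<0$, then $\omega'$ has no zeros.

These hold for (2) with $B=0$, where $\alpha=-\frac12$, and with every $B>0$, where $\alpha=\frac12$. They also hold for $p=\langle\xi\rangle^\alpha$.

**Theorem.** *There is an absolute constant $s_0\geq 3$ with the following property. Assume (H1)–(H3), let $0<\delta<1$, and suppose that either*

* **(a)** $s>2+\beta$ *and* $t_\varepsilon=\varepsilon^{-8+\delta}$, *or*
* **(b)** $s\ge s_0$ *and* $t_\varepsilon=\varepsilon^{-9+\delta}$.

*Then there are $C,\varepsilon_0>0$, depending only on $p,s,\delta$, such that whenever $\|u_0\|_{H^s}\le\varepsilon\le\varepsilon_0$, problem (1) has a unique solution $u\in C([-t_\varepsilon,t_\varepsilon];H^s)$, and*
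$$\sup_{|t|\le t_\varepsilon}\|u(t)\|_{H^s}\le C\varepsilon .$$

Part (a) raises the exponent in [EW] from $2$ to $8-\delta$, at a regularity threshold below $3$. Part (b) passes the $\varepsilon^{-8}$ scale, by using the reversibility of (1). We need neither monotonicity of $p$ nor a finite-order extremum at the origin. In particular, weak surface tension $0<B<\frac13$, which [EW] excludes, is covered.

Our class does not contain the whole class of [EW]: we require smooth symbols, (H2), (H3) and $\alpha\ne-1$. We do not compute $s_0$, and we do not claim that $9$ is optimal.

### Method

From Ifrim and Tataru [IT1–IT4] we take corrected density–flux identities, translated interaction Morawetz functionals (see also [PV]), and the intermediate time scale $\varepsilon^{-6}$. We also use modified energies [HITW, CKSTT] and frequency envelopes [T]. There are three further ingredients.

1. We construct density–flux identities for the quadratic equation (1) with no loss of derivatives.
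2. Bounded frequencies, where dispersion may degenerate and resonances may occur, are treated as one block and controlled by conservation of $L^2$. The bilinear estimate is proved only above a frequency threshold, by a finite iteration that raises the threshold at each step.
3. The quintic and sextic errors in the energy have odd symbols. They therefore vanish at the worst interactions, which gives (b).

## 2. Preliminaries

We use the standard local theory [K, ABFS]. For $s>3/2$, problem (1) is locally well-posed in $H^s$, with continuous dependence on the data. The solution continues, and keeps any higher regularity, as long as its $H^s$ norm stays bounded. The $L^2$ norm is conserved.

It is therefore enough to prove the bound in the Theorem a priori for a nonzero solution $u\in C([0,t_*];H^\infty)$ with $t_*\le t_\varepsilon$. Negative times follow from the symmetry $u(-t,-x)$. For such solutions all dyadic series below converge with all their derivatives.

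Implicit constants may depend on $p$, $s$ and fixed cutoffs. They do not depend on $u$, time intervals, translations or, unless stated, dyadic frequencies. We write $\lambda\gg\Lambda$ if $\lambda/\Lambda$ exceeds a sufficiently large constant of this kind.

### 2.1 The dispersion relation

Replacing $u$ by $-u(t,-x)$ changes $p$ to $-p$. So we may assume that $\operatorname{sgn}(\alpha)\,\omega''(\xi)\sim\xi^{\alpha-1}$ for large $\xi$. Integrating, from infinity if $\alpha<0$, gives $\omega'(\xi)\sim\xi^\alpha$ for large $\xi$. If $\alpha<0$, then (H3) gives $\omega'\sim\langle\xi\rangle^\alpha$ on $\mathbb R$.

In any number $n$ of variables, write
$$\sigma=\sum\xi_j,\qquad \Omega=\sum\omega(\xi_j),\qquad L=\max|\xi_j|,\qquad \Gamma_n=\{\sigma=0\}.$$

**Lemma 1.** *If $\xi$ is large and $0\le\eta\le\xi$, then*
$$\operatorname{sgn}(\alpha)\big(\omega'(\xi)-\omega'(\eta)\big)\gtrsim(1-\eta/\xi)(\xi^\alpha+\langle\eta\rangle^\alpha), \tag{3}$$
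$$\operatorname{sgn}(\alpha)\big(\omega(\xi+\eta)-\omega(\xi)-\omega(\eta)\big)\gtrsim\eta\,\xi^\alpha. \tag{4}$$
*On $\Gamma_4$, for large $L$,*
$$|\Omega|\gtrsim L^{\alpha-2}|\Delta|,\qquad \Delta=(\xi_1+\xi_2)(\xi_1+\xi_3)(\xi_1+\xi_4). \tag{5}$$

*Proof.* If $\eta/\xi$ is below a small constant, one of the two terms on the left of (3) dominates. Otherwise (3) follows by integrating $\omega''$. For (4), apply (3) in $\int_0^\eta(\omega'(\xi+t)-\omega'(t))\,dt$.

On $\Gamma_4$ the function $\Delta=\frac13\sum\xi_j^3$ is symmetric. Up to order and sign there are two cases.

The first is $(\eta_1+\eta_2+\eta_3,-\eta_1,-\eta_2,-\eta_3)$ with $0\le\eta_1\le\eta_2\le\eta_3$. Two applications of (4) give $|\Omega|\gtrsim\eta_2L^\alpha$, while $|\Delta|\lesssim\eta_2L^2$.

The second is $(L,L-y-y',y-L,y'-L)$ with $0\le y\le y'$ and $y+y'\le L$. Here $|\Delta|\le2Lyy'$, and (3) gives
$$|\Omega|=\Big|\int_0^y\big(\omega'(L-t)-\omega'(L-y'-t)\big)dt\Big|\gtrsim yy'L^{\alpha-1}.\qquad\square$$

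Define the smooth, even, symmetric function
$$V(\xi_1,\xi_2)=\frac{\omega(\xi_1)+\omega(\xi_2)}{\xi_1+\xi_2}=\int_0^1\omega'\big(t\xi_1-(1-t)\xi_2\big)dt .$$
Note that $V(\xi,0)=p(\xi)$. If $\xi_1\xi_2<0$ and $|\xi_1|\sim|\xi_2|\sim\nu\gg1$, then $V\sim\nu^\alpha$ and $|\partial^\gamma V|\lesssim\nu^{\alpha-|\gamma|}$. If in addition $|\xi_3|,|\xi_4|\le\ell$, where $1\le\ell\ll\nu$, then (3) gives
$$|V(\xi_1,\xi_2)-V(\xi_3,\xi_4)|\gtrsim\nu^\alpha+\ell^\alpha. \tag{6}$$

### 2.2 Multilinear expressions

Normalize the Fourier transform by $f=\int e^{ix\xi}\hat f\,d\xi$, and put $f^h=f(\cdot+h)$. Define
$$T_m(f_1,\dots,f_n)=\int e^{ix\sigma}m(\xi)\prod\hat f_j(\xi_j)\,d\xi,\qquad T_m=T_m(u,\dots,u).$$
The expression $T_m$ depends only on the symmetrization $\operatorname{Sym}m$. By (1),
$$\partial_xT_m=iT_{\sigma m},\qquad \partial_tT_m=iT_{\Omega m}-iT_{\mathcal Nm}. \tag{7}$$
Here, with $\zeta=\xi_{n+1}$ and the standard basis $\mathbf e_j$,
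$$\mathcal Nm=\frac12\sum_{j=1}^n(\xi_j+\zeta)\,m(\xi+\zeta\mathbf e_j).$$
This symbol has the same symmetrization as $\mathcal N'm=\sum_{j=1}^n\xi_j\,m(\xi+\zeta\mathbf e_j)$.

Let $W$ be the Banach algebra of Fourier transforms of finite measures. If $m\in W$, then $T_m(f_1,\dots,f_n)$ is an integral of products $\prod f_j^{h_j}$ against a measure of total variation $\|m\|_W$. So a product estimate that is uniform in translations applies to $T_m$, at the cost of a factor $\|m\|_W$. We use three standard facts.

* Composition with an affine map does not increase the $W$ norm.
* If $m$ is supported in a box with sides $O(\ell_j)$ and $|\partial^\gamma m|\lesssim A\prod\ell_j^{-\gamma_j}$ for $|\gamma|\le n+1$, then $\|m\|_W\lesssim A$.
* If $m(y,y')$ vanishes at $y=0$, then $m/y=\int_0^1(\partial_ym)(ty,y')\,dt$. Hence $\|m/y\|_W\le\|\partial_ym\|_W$.

### 2.3 The frequency envelope

Fix an even $\psi\in C_c^\infty(-2,2)$ with $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$. Let $u_1=\psi(D)u$, and let $u_\lambda=(\psi(D/\lambda)-\psi(2D/\lambda))u$ for dyadic $\lambda\ge2$. For $\lambda\ge2$, let $u_\lambda^+$ be the positive-frequency part of $u_\lambda$. Set $u_1^+=u_1$.

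Fix $s'$ with $\max\{2+\beta,s-1\}<s'<s$. With time norms taken over $[0,t_*]$, define
$$X^2=\sum_\mu\mu^{2s}\|u_\mu\|_{L^\infty L^2}^2,\qquad c_\lambda=\sup_\mu\,\min\{(\mu/\lambda)^{s'},(\mu/\lambda)^{s+1}\}\,\|u_\mu\|_{L^\infty L^2},$$
$$d_\lambda=\lambda^{1/2}c_\lambda,\qquad e_\lambda=\lambda^\beta d_\lambda .$$
Then $\|u_\lambda\|_{L^\infty L^2}\le c_\lambda$ and $\|u_\lambda\|_{L^\infty}\lesssim d_\lambda$. Young's inequality gives $\sum\lambda^{2s}c_\lambda^2\lesssim X^2$. Also $c_\lambda\sim c_{2\lambda}$, and $\lambda^{s'}c_\lambda$ is nonincreasing. Since $s'>2+\beta$, it follows that
$$\sum_{\mu\gtrsim\lambda}(\mu/\lambda)^{3/2}w_\mu\lesssim w_\lambda\quad(w=c,d,e),\qquad \sum_\mu\mu^{3/2}e_\mu\lesssim X. \tag{8}$$

## 3. Consequences of a bilinear bound

In §§3–5 we fix an interval $I\subset[0,t_*]$ of length at most $\tau$, where $\tau\ge1$, and assume
$$\theta:=X\tau^{1/6}\le1.$$
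The norm $\|\cdot\|_q$ is that of $L^q(I\times\mathbb R)$.

For $\Lambda\ge8$, let $z=z(\Lambda)$ be the least number $z\ge1$ such that
$$\big\|\partial_x\big(u_\lambda^+\,\overline{(u_\mu^+)^h}\big)\big\|_2\le z\,\lambda c_\lambda e_\mu\qquad\text{for all }\lambda\ge\Lambda,\ \mu\le\lambda,\ h\in\mathbb R. \tag{9}$$
Bernstein's inequality gives $z\lesssim\tau^{1/2}$. Our aim is to show that $z\lesssim1$ for a suitable $\Lambda$.

A *piece* of $u_\lambda$ is a translate of $\chi(D)u_\lambda$, where $\|\chi\|_W\lesssim1$. Let $f,g$ be pieces of $u_\lambda,u_\mu$, with $\mu\lesssim\lambda$ and $\lambda\ge\Lambda$. We call them *transversal* if the absolute values of their frequencies lie in two intervals at distance $\gtrsim\lambda$. In that case
$$\|fg\|_2\lesssim z\,c_\lambda e_\mu. \tag{10}$$
To see this, split $f$, and $g$ if $\mu>1$, by the sign of the frequency. Conjugating a factor does not change the modulus of a product. Thus we reduce to an average of the products in (9), with spectrum at distance $\gtrsim\lambda$ from zero. Plancherel's theorem then removes the derivative.

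Next apply the Gagliardo–Nirenberg inequality $\|\rho\|_{L^3_x}^3\lesssim\|\rho\|_{L^1_x}^{5/3}\|\rho_x\|_{L^2_x}^{4/3}$ to $\rho=|u_\lambda^+|^2$. Hölder's inequality in time and (9) give
$$\|u_\lambda\|_6^6\lesssim\tau^{1/3}c_\lambda^{10/3}(z\lambda c_\lambda e_\lambda)^{4/3}\le(\tau^{1/6}z\,c_\lambda d_\lambda e_\lambda)^2\qquad(\lambda\ge\Lambda).$$
Hence, for pieces $f_j$ of $u_{\lambda_j}$ with $\lambda_1\ge\lambda_2\ge\lambda_3$ and $\lambda_1\gg\Lambda$,
$$\|f_1f_2f_3\|_2\lesssim\tau^{1/6}z\,c_{\lambda_1}d_{\lambda_2}e_{\lambda_3}. \tag{11}$$
Indeed, use (10) if $\lambda_3\le\lambda_1/8$, and the $L^6$ bound otherwise.

**Lemma 2.** *Let $f_j$ be pieces of $u_{\lambda_j}$, with $\lambda_1\ge\dots\ge\lambda_n$ and $\lambda_2\gg\Lambda$. Let $P=\psi(D/r)$ with $0<r\le\lambda_1/200$. Put*
$$\Pi=(\lambda_1\lambda_2)^{-1/2}(\lambda_{n-1}\lambda_n)^\beta\prod_{j=1}^nd_{\lambda_j}.$$
*Then*
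$$\|P(f_1\cdots f_n)\|_1\lesssim z^2\,\Pi\cdot\begin{cases}1,&n=4\text{ and }\lambda_4\le\lambda_1/200,\\ \tau^{1/6},&n=5,\\ \tau^{1/3},&n\ge6.\end{cases}$$

The quantity $\Pi$ can only increase if the two powers $-\frac12$, or the two powers $\beta$, are moved to any other pair of indices.

*Proof.* For $n\ge6$, apply (11) to $f_1f_3f_n$ and $f_2f_4f_{n-1}$, and put the other factors in $L^\infty$.

For $n=4,5$, split each factor into $O(1)$ pieces with spectra in intervals of length $\lambda_1/100$. If $P$ does not annihilate one of the resulting products, we can choose $\xi_j$ in the spectra with $|\sigma|\le\lambda_1/100$. Relabel so that $|\xi_j|$ is nonincreasing. This changes each $\lambda_j$ by at most a constant factor, and $|\sigma|\le|\xi_1|/50$.

If $n=4$, then $|\xi_4|\le|\xi_1|/50$, so $|\xi_1+\xi_2+\xi_3|\le|\xi_1|/25$. This forces $|\xi_3|\le0.52|\xi_1|$ and $|\xi_2|\ge0.48|\xi_1|$. The pairs $(f_1,f_3)$ and $(f_2,f_4)$ are therefore transversal, and we apply (10) twice.

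If $n=5$, then $|\xi_5|\le\frac34|\xi_1|$. Otherwise three frequencies of the same sign would give $|\sigma|\ge\frac14|\xi_1|$. Apply (10) to $f_1f_5$ and (11) to $f_2f_3f_4$. $\square$

## 4. Approximate conservation laws

Let $\mathcal A_n(\lambda)$ be the class of sums
$$\sum T_{m_{\lambda_1,\dots,\lambda_n}}(u_{\lambda_1},\dots,u_{\lambda_n}),\qquad \|m_{\lambda_1,\dots,\lambda_n}\|_W\lesssim(\lambda^{-2}\lambda_1\cdots\lambda_n)^{3/2},$$
over dyadic tuples whose two largest entries are $\gtrsim\lambda$. We call these two entries *principal*. On these tuples $\lambda^{-2}\lambda_1\cdots\lambda_n\gtrsim1$.

A sum over dyadic $\nu\gtrsim\lambda$ of uniformly bounded elements of $\mathcal A_n(\nu)$ belongs to $\mathcal A_n(\lambda)$. By (8),
$$\|G\|_{L^\infty L^1}\lesssim X^{n-2}c_\lambda^2\qquad\text{for }G\in\mathcal A_n(\lambda). \tag{12}$$

A symmetric $q\in C_c^\infty([-4\lambda,4\lambda]^2)$ is *admissible at scale $\lambda$* if $|\partial^\gamma q|\le C_\gamma\lambda^{-|\gamma|}$ and $q(\xi,-\xi)$ is constant for $|\xi|\le\lambda/4$. It is *annular* if it is also supported where $\xi_1\xi_2<0$ and $|\xi_1|,|\xi_2|\ge\lambda/4$.

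**Proposition 3.** *Let $q$ be admissible at scale $\lambda\gg\Lambda$. Then*
$$\partial_t(T_q+\rho_3+\rho_4)=\partial_x(T_{Vq}+F_3+F_4)+S,\qquad \|S\|_1\lesssim z^2X^2c_\lambda^2, \tag{13}$$
*where $\rho_n,F_n\in\mathcal A_n(1)$. If $q$ is annular, then $\rho_n,F_n\in\mathcal A_n(\lambda)$. These expressions do not depend on $I$. The bounds depend on the constants $C_\gamma$, but the threshold for $\lambda/\Lambda$ does not.*

*Proof.* We choose a small $\kappa_0$, then a large $K$, then a small $\kappa$, all depending only on $p$. Put $P=\psi(D/(\kappa\lambda))$ and $a(\xi)=q(\xi,-\xi)$. The function $a$ is even.

**Step 1: the cubic source.** By (7) and symmetry,
$$\partial_tT_q=\partial_xT_{Vq}-iT_r,\qquad r(\xi_1,\xi_2,\xi_3)=(\sigma-\xi_1)\,q(\xi_1,\sigma-\xi_1).$$
The function $r+\psi(\sigma/(\kappa\lambda))\,\xi_1a(\xi_1)$ depends only on $(\xi_1,\sigma)$ and vanishes at $\sigma=0$. It equals $\sigma f$ with $\|f\|_W\lesssim1$. If $q$ is annular, then $|\xi_1|,|\xi_2+\xi_3|\ge\lambda/8$ on its support. So $T_f$ is an acceptable flux, and the remaining source is
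$$\tfrac i3PT_A,\qquad A=\sum_{j=1}^3\xi_ja(\xi_j).$$

Subtracting $a(0)$ from $a$ changes $A$ by $a(0)\sigma$. This gives a flux in $\mathcal A_3(1)$, which is zero in the annular case. We may thus assume that $a=0$ on $[-\lambda/4,\lambda/4]$ and $|a^{(k)}|\lesssim\langle\xi\rangle^{-k}$.

The operator $P$ preserves the classes $\mathcal A_n$. Because it is applied to every remaining term, identities between symbols are needed only on the slab $|\sigma|\le2\kappa\lambda$.

**Step 2: the cubic correction.** Write $\psi(|\xi|)-\psi(2|\xi|)$, for $\xi\in\mathbb R^3$, as a finite sum of smooth even functions, each supported in two opposite balls of radius $\kappa$. Their dilates by dyadic $\nu\ge\lambda/8$ sum to $1$ on the support of $A$. Fix one such dilate $\chi$ whose support meets the slab. On that support, $|\sigma|=O(\kappa\nu)$.

Write $G\equiv G'$ if $P(G-G')=\partial_t\rho+\partial_xF$ with $\rho,F\in\mathcal A_3(\nu)+\mathcal A_4(\nu)$. It suffices to prove that
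$$T_{\chi A}\equiv S_4+S_5,\qquad S_n\in\mathcal A_n(\nu), \tag{14}$$
where $\min\lambda_j\le\max\lambda_j/200$ in every tuple of $S_4$. In our construction the principal frequencies will be at least $\nu/C$, with $C$ independent of $\kappa$ and $q$. So for small $\kappa$, Lemma 2 and (8) give
$$\|P(S_4+S_5)\|_1\lesssim z^2(X^2+\tau^{1/6}X^3)c_\nu^2\lesssim z^2X^2c_\nu^2 .$$
Summing over $\chi$ and $\nu$ then proves (13).

Suppose first that all $|\xi_j|\ge\kappa_0\nu$ on the support of $\chi$. For small $\kappa$, (4) gives $|\Omega|\gtrsim\nu^{1+\alpha}$ there. Set $b=\chi A/\Omega$.

Otherwise, after relabeling, $|\xi_3|$ and $|\xi_1+\xi_2|$ are at most $3\kappa_0\nu$ on the support. Let $V_a$ be defined like $V$, with $\xi a(\xi)$ in place of $\omega$. Evaluating $V$ and $V_a$ at $(\xi_1,\xi_2)$, we have
$$A=\sigma V_a+\xi_3(a(\xi_3)-V_a),\qquad \Omega=\sigma V+\xi_3(p(\xi_3)-V).$$
Therefore
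$$\chi A=\Omega b+\sigma(\chi V_a-Vb),\qquad b=\chi\,\frac{a(\xi_3)-V_a}{p(\xi_3)-V}.$$
By (6), the denominator has modulus $\gtrsim\nu^\alpha+\langle\xi_3\rangle^\alpha$.

In both cases $b$ is even, is supported where $|\xi_1|\sim|\xi_2|\sim\nu$ and $|\xi_3|\lesssim\nu$, and satisfies
$$|\partial^\gamma b|\lesssim\nu^{-\gamma_1-\gamma_2}\langle\xi_3\rangle^{\beta-\gamma_3}. \tag{15}$$
In the second case $\chi V_a-Vb$ also satisfies (15). These symbols define elements of $\mathcal A_3(\nu)$. By (7), $T_{\chi A}\equiv T_{\mathcal Nb}$.

Decompose (15) dyadically in $\xi_3$ and use $\beta<1$. For $\mu\ge1$ and $j=1,2$, this gives
$$\|\psi(\xi_3/\mu)b\|_W+\nu\|\psi(\xi_3/\mu)\partial_jb\|_W\lesssim\mu,\qquad \|\partial_3b\|_W\lesssim1, \tag{16}$$
$$\|\nabla^k(\xi_3b)\|_W\lesssim\sum_{\mu\lesssim\nu}\mu^{1+\beta-k}\lesssim\nu^{2-k}\qquad(k=0,1,2). \tag{17}$$

**Step 3: quartic terms with frequencies of different sizes.** Let $\Theta=\prod_{j=1}^4\vartheta(\xi_j/\nu)$. Here $\vartheta$ is smooth and even, equals $1$ for $1/K\le|\xi|\le K$, and is supported in $1/(2K)\le|\xi|\le2K$.

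With $\xi=(\xi_1,\xi_2,\xi_3)$ and $\zeta=\xi_4$, we have
$$\mathcal N'b=(\xi_1+\xi_2+\xi_3+\zeta)\,b(\xi)+r_4,$$
$$r_4=\zeta\sum_{j=1}^3\xi_j\int_0^1\partial_jb(\xi+t\zeta\mathbf e_j)\,dt-\zeta b(\xi).$$
Multiplied by $1-\Theta$, the first term gives a flux in $\mathcal A_4(\nu)$.

Now restrict $r_4$ to a dyadic block $(\lambda_1,\dots,\lambda_4)$ and use (16). The term $j=1$ has $W$ norm $\lesssim\lambda_4\lambda_1\lambda_3/\nu$, and it vanishes unless $\lambda_2\sim\nu$. The term $j=2$ is analogous. The other two terms have norm $\lesssim\lambda_3\lambda_4$, and they vanish unless $\lambda_1\sim\lambda_2\sim\nu$. So each term has norm $\lesssim\nu^{-2}\lambda_1\lambda_2\lambda_3\lambda_4$.

On the support of each term, two frequencies are $\gtrsim\nu$ and at least one is $\sim\nu$. Hence $S_4=T_{(1-\Theta)r_4}\in\mathcal A_4(\nu)$. On the support of $1-\Theta$, some $|\xi_j|$ is at most $\nu/K$ or at least $K\nu$. For large $K$ and $\nu$, every tuple of $S_4$ therefore has $\min\lambda_j\le\max\lambda_j/200$.

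**Step 4: quartic terms with comparable frequencies.** It remains to treat $m=\operatorname{Sym}(\Theta\,\mathcal Nb)$. This symbol is symmetric and odd, and
$$\|\nabla^km\|_W\lesssim\nu^{2-k}\qquad(k=0,1,2).$$
For the term $j=3$ of $\mathcal Nb$ this follows from (17). For $j=1,2$ it follows from (15), because $\Theta$ forces $|\xi_3|\sim\nu$. The same bounds hold for the restriction of $m$ to each orthant, which we again call $m$.

We claim that, on the slab,
$$m=\Omega\tilde b+\sigma f,\qquad \|\tilde b\|_W+\|f\|_W\lesssim\nu^2, \tag{18}$$
with $\tilde b$ and $f$ supported where all $|\xi_j|\sim\nu$. Put $\psi_\nu=\psi(\sigma/(16\kappa\nu))$, which equals $1$ on the slab.

If all four signs agree, then $m=0$ on the slab. If exactly three agree, then (5) gives $|\Omega|\gtrsim\nu^{1+\alpha}$ near the support of $\psi_\nu m$. We take $\tilde b=\psi_\nu m/\Omega$ and $f=0$. Then $\|\tilde b\|_W\lesssim\nu^{1-\alpha}\le\nu^2$.

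Finally, suppose $\xi_1,\xi_2>0>\xi_3,\xi_4$. On $\Gamma_4$ use the coordinates $\xi_1$, $y=\xi_1+\xi_3$ and $y'=\xi_1+\xi_4$. Then
$$\Omega=yy'H,\qquad H=\int_0^1\!\!\int_0^1\omega''(\xi_1-ty-t'y')\,dt\,dt'.$$
The argument of $\omega''$ lies between $\min|\xi_j|$ and $\max|\xi_j|$. So on the relevant region, $1/H$ agrees with a symbol of $W$ norm $\lesssim\nu^{1-\alpha}$.

If $y=0$ or $y'=0$, then $-\xi$ is a permutation of $\xi$, so $m=0$ by oddness. Thus $m|_{\Gamma_4}=yy'm'$ with $\|m'\|_W\lesssim\|\nabla^2m\|_W\lesssim1$. Regard $m'/H$ as a function of $(\xi_1,\xi_3,\xi_4)$ and set $\tilde b=\psi_\nu m'/H$. Then $\|\tilde b\|_W\lesssim\nu^{1-\alpha}$. Moreover $m-\Omega\tilde b$ vanishes on $\Gamma_4$, so it equals $\sigma f$ with
$$\|f\|_W\le\|\partial_2(m-\Omega\tilde b)\|_W\lesssim\nu .$$
Here we used that $m'/H$ does not depend on $\xi_2$. This proves (18).

The expressions $T_{\tilde b}$ and $T_f$ lie in $\mathcal A_4(\nu)$. So $T_m\equiv T_{\mathcal N'\tilde b}$, and we let $S_5$ be the sum of these terms over the orthants. On a dyadic block, the $j$-th term of $\mathcal N'\tilde b$ has norm $\lesssim\lambda_j\nu^2$. It vanishes unless the three frequencies other than $\lambda_j,\lambda_5$ are $\sim\nu$ and $\lambda_j\lambda_5\gtrsim\nu$. In that case
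$$\lambda_j\nu^2\lesssim(\nu\lambda_j\lambda_5)^{3/2}\sim(\nu^{-2}\lambda_1\cdots\lambda_5)^{3/2}.$$
Hence $S_5\in\mathcal A_5(\nu)$, which proves (14). $\square$

## 5. The bilinear estimate

Given $\Lambda$, fix a dyadic $R\gg\Lambda$, and keep the notation $z=z(\Lambda)$.

**Lemma 4.** *Let $q$ be annular at scale $\lambda\ge R$. Let $q'$ be either annular at a scale $\mu\in[R,\lambda]$, or admissible at scale $R$. In the second case put $\mu=1$ and allow constants to depend on $R$. Then, uniformly in $h$,*
$$\Big|\int_I\!\int\big(T_{Vq}\,T_{q'}^h-T_q\,T_{Vq'}^h\big)dx\,dt\Big|\lesssim(\lambda^\alpha+\mu^\alpha)(1+\theta z^2)\,c_\lambda^2e_\mu^2. \tag{19}$$

*Proof.* Write (13) for $q$ as $\partial_t\rho=\partial_xF+S$. Write its translate by $h$ for $q'$ as $\partial_t\rho'=\partial_xF'+S'$. Then
$$\frac d{dt}\iint_{x<y}\rho(x)\rho'(y)=\int(F\rho'-\rho F')\,dx+\iint_{x<y}\big(S(x)\rho'(y)+\rho(x)S'(y)\big).$$
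By (12) and (13),
$$\Big|\int_I\!\int(F\rho'-\rho F')\Big|\lesssim(1+X^2z^2)\,c_\lambda^2c_\mu^2 .$$

The quartic part of this integral is the one in (19). Every other term is $O(\max\{1,\lambda^\alpha\})$ times $\iint GG'$, where $G\in\mathcal A_n(\lambda)$, $G'\in\mathcal A_{n'}(\mu)$ and $k=n+n'-4\ge1$.

Inserting $P$ does not change a spatial integral, so Lemma 2 applies to these terms. Put the powers $-\frac12$ on the principal frequencies of $G$. Put the powers $\beta$ on one principal frequency of $G'$ and on one of the $k$ nonprincipal frequencies. Summing with (8) gives
$$\Big|\iint GG'\Big|\lesssim z^2\tau^{\min\{k,2\}/6}X^kc_\lambda^2d_\mu e_\mu\le\theta z^2c_\lambda^2d_\mu e_\mu .$$
To finish, note that $X^2\le\theta$, that $c_\mu^2\le d_\mu e_\mu$, and that $\max\{1,\lambda^\alpha\}d_\mu\le(\lambda^\alpha+\mu^\alpha)e_\mu$. $\square$

**Proposition 5.** *For every $\Lambda\geq 8$ there are $\Lambda'\ge\Lambda$ and $C_\Lambda$, independent of $u$, $I$ and $\tau$, such that*
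$$z(\Lambda')^2\le C_\Lambda\big(1+\theta z(\Lambda)^2\big).$$

*Proof.* We estimate the left side of (9) for $\lambda\ge\Lambda'$. Let $K_1$ be a large constant, and take $\Lambda'\ge K_1R$. For $f=\chi(D)u$, let $q_f$ be the symmetric symbol with $T_{q_f}=|f|^2$.

**Case 1: $R\le\mu\le\lambda/K_1$.** Put $f=u_\lambda^+$, $g=u_\mu^+$ and $Y=\sup_h\|fg^h\|_2<\infty$.

If $\alpha>0$, take $q=\lambda^\alpha q_f/V$ and $q'=q_g$. The integral in (19) equals
$$\lambda^\alpha\|fg^h\|_2^2+O(\mu^\alpha)Y^2 .$$
If $\alpha<0$, take $q=q_f$ and $q'=\mu^\alpha q_g/V$. The integral equals
$$-\mu^\alpha\|fg^h\|_2^2+O(\lambda^\alpha)Y^2 .$$
In both cases the error is bounded by writing it as an average of products of translates and applying Cauchy–Schwarz.

Take the supremum over $h$. For large $K_1$ the error is absorbed, and we get $Y^2\lesssim(1+\theta z^2)c_\lambda^2e_\mu^2$. The derivative in (9) costs a factor $O(\lambda)$.

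**Case 2: $\mu<R$.** Keep $f$ and $q$ as in Case 1. Let $g=\phi(D)u$, where
$$\phi=\psi(\cdot/R),\qquad q'=\phi(\xi_1)\phi(\xi_2)\qquad\text{if }\alpha>0,$$
$$\phi=\sqrt{\omega'}\,\psi(\cdot/R),\qquad q'=\phi(\xi_1)\phi(\xi_2)/V\qquad\text{if }\alpha<0.$$
In the second case $V>0$ everywhere, by (H3). In both cases $q'(\xi,-\xi)=\psi(\xi/R)^2$. So $q'$ is admissible at scale $R$, with constants depending on $R$.

With $Y$ defined as before, the integral in (19) equals, respectively,
$$\lambda^\alpha\|fg^h\|_2^2+O_R(1)Y^2\qquad\text{or}\qquad-\|fg^h\|_2^2+O_R(\lambda^\alpha)Y^2 .$$
If $\Lambda'$ is large in terms of $R$, we obtain $Y^2\lesssim_R(1+\theta z^2)c_\lambda^2e_1^2$. This suffices, because $u_\mu^+=\chi(D)g$ with $\|\chi\|_W\lesssim_R1$, and $e_1\lesssim_Re_\mu$.

**Case 3: $\lambda/K_1<\mu\le\lambda$.** Split $u_\lambda^+$ and $u_\mu^+$ smoothly into $O(1/\iota)$ pieces with spectra in intervals of length $\iota\lambda$, where $\iota$ is a small constant. Let $f$ and $g$ be one piece of each, and put $Y=\sup_h\|\partial_x(f\overline{g^h})\|_2$.

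Apply (19) to the pairs $(\lambda^{-\alpha}Vq_f,\,q_g)$ and $(q_f,\,\lambda^{-\alpha}Vq_g)$, and subtract. With $m=(V(\xi_1,\xi_2)-V(\xi_3,\xi_4))^2$, this gives
$$\Big|\iint T_m(f,\bar f,g^h,\overline{g^h})\Big|\lesssim_\iota\lambda^{2\alpha}(1+\theta z^2)c_\lambda^2e_\mu^2. \tag{20}$$

The two values of $V$ are the averages over $t\in[0,1]$ of $\omega'$ at $t\xi_1-(1-t)\xi_2$ and at $(1-t)\xi_3-t\xi_4$. On $\Gamma_4$ these points differ by $\xi_1+\xi_4$. Hence, on $\Gamma_4$,
$$m=-(\xi_1+\xi_4)(\xi_2+\xi_3)H^2,$$
where $H$ is an average of $\omega''$ over convex combinations of $\xi_1,-\xi_2,\xi_3,-\xi_4$.

Let $H_0$ be the value of $H$ at the center of the frequency box. Then $|H_0|\sim\lambda^{\alpha-1}$. On the box, $H^2/H_0^2-1$ agrees with a symbol of $W$ norm $O(\iota)$. So the integral in (20) equals
$$H_0^2\Big(\|\partial_x(f\overline{g^h})\|_2^2+O(\iota)Y^2\Big).$$
For small $\iota$ we get $Y^2\lesssim\lambda^2(1+\theta z^2)c_\lambda^2e_\mu^2$. Summing over the pieces completes the proof. $\square$

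Start from $z(8)^2\lesssim\tau$ and apply Proposition 5 a total of $k$ times. This gives $\Lambda_k$ and $C_k$, depending only on $p,s,k$, such that
$$z(\Lambda_k)^2\le C_k(1+\theta^k\tau). \tag{21}$$

## 6. Proof of part (a)

From now on constants may depend on $\delta$. The quantity $X$ is continuous in $t_*$, and is $O(\varepsilon)$ at $t_*=0$. It also controls $\sup_t\|u(t)\|_{H^s}$. So it suffices to show that $X\le M\varepsilon$ implies $X\le M\varepsilon/2$, for a large constant $M$ and all sufficiently small $\varepsilon$.

Assume $X\le M\varepsilon$ and take $\tau=\varepsilon^{-6+\delta/2}$. For small $\varepsilon$,
$$\theta\le M\varepsilon^{\delta/12}\le\varepsilon^{\delta/24}.$$
Choose $k=\lceil144/\delta\rceil$ and $\Lambda=\Lambda_k$. Then $\theta^k\tau\le1$, and (21) gives
$$z(\Lambda)\lesssim1\quad\text{on every interval }I\subset[0,t_*]\text{ with }|I|\le\tau. \tag{22}$$
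Neither $\Lambda$ nor this bound depends on $M$.

For $\lambda\gg\Lambda$, apply Proposition 3 with $T_q=2|u_\lambda^+|^2$, and put $E_\lambda=\int(T_q+\rho_3+\rho_4)\,dx$. By (12), (13) and (22),
$$\big|E_\lambda-\|u_\lambda\|_{L^2_x}^2\big|\lesssim Xc_\lambda^2,\qquad \int_I|E_\lambda'|\,dt\lesssim X^jc_\lambda^2, \tag{23}$$
with $j=2$.

We now show that (23), with $j=2$ or $j=3$, closes the bootstrap for $t_*\le\varepsilon^{-6-j+\delta}$. Cover $[0,t_*]$ by $O(\varepsilon^{-j+\delta/2})$ intervals of length at most $\tau$. For $\lambda\gg\Lambda$ we obtain
$$\|u_\lambda\|_{L^\infty L^2}^2\le\|u_\lambda(0)\|_{L^2}^2+C(M\varepsilon+M^j\varepsilon^{\delta/2})c_\lambda^2 .$$
For the finitely many remaining $\lambda$, conservation of $L^2$ gives $\|u_\lambda\|_{L^\infty L^2}\le\varepsilon$. Multiply by $\lambda^{2s}$ and sum:
$$X^2\le C\varepsilon^2+C(M\varepsilon+M^j\varepsilon^{\delta/2})X^2 ,$$
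with $C$ independent of $M$. Choose $M$ large and then $\varepsilon_0$ small. This gives $X\le M\varepsilon/2$, and proves (a). $\square$

## 7. Proof of part (b)

We keep the setting of §6, including (22). For $\lambda\gg\Lambda$ we construct an energy that satisfies (23) with $j=3$.

The integral $\mathcal I(m)=\int T_m\,dx$ depends only on the symmetrization of $m$ on $\Gamma_n$. For symmetric $m$ we now use the symmetrized form of $\mathcal N$:
$$\mathcal Nm=\frac1{n+1}\sum_{i<j}(\xi_i+\xi_j)\,m\big(\xi_i+\xi_j,(\xi_l)_{l\ne i,j}\big).$$
It maps even symbols to odd symbols.

### 7.1 A symbol class

On $\Gamma_n$, $n\ge3$, let $\ell$ be $1$ plus the third largest of the $|\xi_j|$. Put $\mathcal D=\partial_1-\partial_2$, and let $\nabla$ denote derivatives along $\Gamma_n$.

Let $\mathcal M_n$ be the class of smooth symmetric functions on $\Gamma_n$ that are supported in $L\gtrsim\lambda$ and satisfy
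$$|\nabla^j\mathcal D^km|\le C_{jk}\,\ell^{N_{jk}}L^{-k}\qquad(j,k\ge0) \tag{24}$$
wherever $\xi_1,\xi_2$ are the two entries of largest modulus. The constants $C_{jk}$ are uniform in $\lambda$. For every symbol below, the exponents $N_{jk}$ are absolute. In particular they do not depend on $s$ or $\delta$. Where $\ell\gtrsim L$, condition (24) only says that all derivatives are polynomially bounded in $L$.

On a dyadic block $\lambda_1\ge\dots\ge\lambda_n$, a symbol in $\mathcal M_n$ agrees on $\Gamma_n$ with a symbol of $W$ norm
$$\lesssim\lambda_3^N, \tag{25}$$
for some absolute $N$. This is clear if $\lambda_3\sim\lambda_1$. Otherwise, use the coordinates $(\xi_1,\xi_3,\dots,\xi_n)$, in which $\mathcal D$ is the first partial derivative, and a box with sides $\lambda_1,\lambda_3,\dots,\lambda_3$.

**Lemma 6.** *(i) The operator $\mathcal N$ maps $\mathcal M_n$ into $\mathcal M_{n+1}$. (ii) If $r\in\mathcal M_4$ is odd, then $r/\Omega$ extends to an even element of $\mathcal M_4$.*

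*Proof.* (i) The support condition and the polynomial bounds are immediate. So suppose that $\ell\ll L$ and that $\xi_1,\xi_2$ are the large entries.

The terms with $i,j\ge3$ clearly satisfy (24). The term $(i,j)=(1,2)$ depends only on $\xi_3,\dots,\xi_{n+1}$, so it also satisfies (24). Suppressing the unchanged variables, the terms $(1,j)$ and $(2,j)$ add up to
$$(\xi_1+\xi_j)\,\xi_j\int_0^1(\mathcal Dm)\big(\xi_1+t\xi_j,\,\xi_2+(1-t)\xi_j\big)dt+(\xi_1+\xi_2+2\xi_j)\,m(\xi_1,\xi_2+\xi_j).$$
This satisfies (24), because $\mathcal Dm$ gains a factor $L^{-1}$ and $|\xi_1+\xi_2|\lesssim\ell$.

(ii) Both $r$ and $\Omega$ are odd and symmetric, so they vanish on the three planes $\xi_1+\xi_j=0$, $j=2,3,4$. The three functions $\xi_1+\xi_j$ are coordinates on $\Gamma_4$. Hence $r/\Delta$ and $\Omega/\Delta$ are smooth, with polynomially bounded derivatives. By (5), the same holds for $r/\Omega$.

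It remains to check (24) when $\ell\ll L$. Put $w=\xi_3+\xi_4$. Then
$$\Omega=wG,\qquad G=V(\xi_3,\xi_4)-V(\xi_1,\xi_2).$$
By (6) and (H1), $|G|^{-1}\lesssim\ell$ and $|\nabla^j\mathcal D^kG|\lesssim\ell|G|L^{-k}$. So $1/G$ satisfies (24). The same is true of
$$\frac rw=\int_0^1\big((\partial_4-\partial_2)r\big)(\xi_1,-\xi_1-tw,\xi_3,-\xi_3+tw)\,dt,$$
because along this segment the first two entries have size $\sim L$ and the last two have size at most $\ell$. $\square$

### 7.2 The energy

Let $a(\xi)=(\psi(\xi/\lambda)-\psi(2\xi/\lambda))^2$ and $m_2=a(\xi_1)$ on $\Gamma_2$. Then $\mathcal I(m_2)=\|u_\lambda\|_{L^2_x}^2$ and $\mathcal Nm_2=-A/3$, with $A$ as in §4. Define
$$m_3=\mathcal Nm_2/\Omega,\qquad m_4=\mathcal Nm_3/\Omega .$$
On $\Gamma_3$, the quotient $A/\Omega$ is the sum of the symbols $b$ from Step 2 of Proposition 3. So $m_3\in\mathcal M_3$ by (15), and $m_4\in\mathcal M_4$ by Lemma 6. Both are even.

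Consider the lines in $\Gamma_5$ spanned by
$$(1,1,1,1,-4),\qquad(1,1,1,-1,-2), \tag{26}$$
and by their permutations. By (4), $|\Omega|\gtrsim L^{1+\alpha}$ on these lines for large $L$. Since $|\nabla\Omega|\lesssim L^\alpha$ near them, the same bound holds in a conic neighborhood, on which $\ell\sim L$.

Choose a smooth, even, symmetric function $\chi$ on $\Gamma_5\setminus\{0\}$ that is homogeneous of degree zero, is supported in this neighborhood, and equals $1$ near the lines. Then
$$m_5=\chi\,\mathcal Nm_4/\Omega$$
is an even element of $\mathcal M_5$. Put $E_\lambda=\sum_{n=2}^5\mathcal I(m_n)$. By (7),
$$E_\lambda'=-i\,\mathcal I(r_5)-i\,\mathcal I(r_6),\qquad r_5=(1-\chi)\mathcal Nm_4,\quad r_6=\mathcal Nm_5 .$$
The symbols $r_5\in\mathcal M_5$ and $r_6\in\mathcal M_6$ are odd.

**Lemma 7.** *There is an absolute $N$ such that, for $n=5,6$ and $\lambda_1\ge\dots\ge\lambda_n$,*
$$\int_I\Big|\int T_{r_n}(u_{\lambda_1},\dots,u_{\lambda_n})\,dx\Big|\,dt\lesssim\tau^{(n-5)/6}\,\lambda_3^N\,c_{\lambda_1}c_{\lambda_2}\prod_{j\ge3}e_{\lambda_j}.$$

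*Proof.* The left side vanishes unless $\lambda_1\sim\lambda_2\gtrsim\lambda$. Fix small constants $\iota\ll\iota_0\ll1$. Split each factor into $O(1)$ pieces $f_j$ with spectra in intervals of length $\iota\lambda_1$. For a product that contributes, choose $\xi\in\Gamma_n$ in its frequency support and relabel so that $|\xi_j|$ is nonincreasing. All the product estimates below are uniform under independent translations of the factors.

**The case $n=5$.** Suppose first that $|\xi_1|-|\xi_4|\ge\iota_0L$ and $|\xi_2|-|\xi_5|\ge\iota_0L$. Apply (10) to $f_1f_4$ and $f_2f_5$, put $f_3$ in $L^\infty$, and use (25).

Otherwise four of the moduli agree up to $\iota_0L$. Since $\sigma=0$, the point $\xi$ then lies, after a permutation, within $O(\iota_0L)$ of one of the lines (26) or of the line spanned by $(1,1,-1,-1,0)$. Near the lines (26), $r_5$ vanishes on the whole box.

In the remaining case, relabel so that $\xi$ is close to $L(1,1,-1,-1,0)$. If $\xi_1+\xi_3=\xi_2+\xi_4=0$, then $-\xi$ is a permutation of $\xi$, so $r_5=0$. Taylor's formula gives
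$$r_5=(\xi_1+\xi_3)r'+(\xi_2+\xi_4)r'',$$
where $r',r''$ have polynomially bounded derivatives. Since $\lambda_3\sim\lambda_1$ here, they satisfy (25). Estimate the first term by
$$\|\partial_x(f_1f_3)\|_2\,\|f_2f_5\|_2\,\|f_4\|_\infty ,$$
using (9) and (10). The second term is symmetric.

**The case $n=6$.** If $|\xi_1|-|\xi_6|\ge\iota_0L$, apply (10) to $f_1f_6$ and (11) to $f_2f_3f_4$. Put $f_5$ in $L^\infty$ and use (25).

Otherwise all six moduli nearly agree. After relabeling, $\xi$ is close to $L(1,1,1,-1,-1,-1)$. By oddness, $r_6=0$ when $\xi_1+\xi_4=\xi_2+\xi_5=0$. As before,
$$r_6=(\xi_1+\xi_4)r'+(\xi_2+\xi_5)r'',$$
with $r',r''$ satisfying (25). Estimate the first term by
$$\|\partial_x(f_1f_4)\|_2\,\|f_2f_3f_5\|_2\,\|f_6\|_\infty,$$
using (9) and (11). The second term is symmetric. $\square$

### 7.3 Conclusion

Fix an absolute $N\geq 0$ that works in Lemma 7 and in (25) for $m_3,m_4,m_5$. Set $s_0=N+3$.

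If $s\ge s_0$, then $\sum_\mu\mu^Ne_\mu\lesssim X$. By (25) and (8), $|\mathcal I(m_n)|\lesssim X^{n-2}c_\lambda^2$ for $n=3,4,5$. This is the first bound in (23). Summing Lemma 7 gives
$$\int_I|E_\lambda'|\,dt\lesssim(X^3+\tau^{1/6}X^4)c_\lambda^2\lesssim X^3c_\lambda^2 .$$
So (23) holds with $j=3$. The argument of §6 then closes the bootstrap for $t_*\le\varepsilon^{-9+\delta}$. This proves (b). $\square$

## References

* [ABFS] L. Abdelouhab, J. Bona, M. Felland, J.-C. Saut, *Nonlocal models for nonlinear, dispersive waves*, Physica D 40 (1989).
* [CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Sharp global well-posedness for KdV and modified KdV on $\mathbb R$ and $\mathbb T$*, J. Amer. Math. Soc. 16 (2003).
* [EW] M. Ehrnström, Y. Wang, *Enhanced existence time of solutions to evolution equations of Whitham type*, arXiv:2008.12722.
* [EW2] M. Ehrnström, Y. Wang, *Enhanced existence time of solutions to the fractional Korteweg–de Vries equation*, arXiv:1804.06297.
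* [HITW] J. Hunter, M. Ifrim, D. Tataru, T. K. Wong, *Long time solutions for a Burgers–Hilbert equation via a modified energy method*, Proc. Amer. Math. Soc. 143 (2015).
* [IPT] M. Ifrim, B. Pineau, D. Tataru, *Rough global solutions for 3D gravity waves with nonlocalized data*, arXiv:2611.36584.
* [IT1] M. Ifrim, D. Tataru, *Global solutions for 1D cubic defocusing dispersive equations: Part I*, arXiv:2205.12212.
* [IT2] M. Ifrim, D. Tataru, *Long time solutions for 1D cubic dispersive equations, Part II: the focusing case*, arXiv:2210.17007.
* [IT3] M. Ifrim, D. Tataru, *Global solutions for 1D cubic dispersive equations, Part III: the quasilinear Schrödinger flow*, arXiv:2306.00570.
* [IT4] M. Ifrim, D. Tataru, *Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations*, arXiv:2410.10052.
* [K] T. Kato, *Quasi-linear equations of evolution, with applications to partial differential equations*, Lecture Notes in Math. 448 (1975).
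* [KG] *Enhanced lifespan bounds for 1D quasilinear Klein–Gordon flows*, arXiv:2602.08055.
* [KT] M. Kamet, A. Tesfahun, *Enhanced lifespan of solutions to Whitham–Boussinesq system with surface tension*, arXiv:2609.23612.
* [MPV] L. Molinet, D. Pilod, S. Vento, *On well-posedness for some dispersive perturbations of Burgers' equation*, arXiv:1702.03191; see also the sequel arXiv:2506.17801.
* [PSTT] D. Pilod, S. Selberg, N. Taki, A. Tesfahun, *Improved existence time for the Whitham equation and a Whitham–Boussinesq system*, arXiv:2508.08809.
* [PV] F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).
* [T] T. Tao, *Global regularity of wave maps II. Small energy in two dimensions*, Comm. Math. Phys. 224 (2001).
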